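\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\CA{\mathcal{A}}
\newcommand\CB{\mathcal{B}}
\newcommand\CH{\mathcal{H}}
\newcommand\CK{\mathcal{K}}
\newcommand\CN{\mathcal{N}}
\newcommand\CO{\mathcal{O}}
\newcommand\CP{\mathcal{P}}
\newcommand\CT{\mathcal{T}}
\newcommand\CV{\mathcal{V}}
\newcommand\sE{\mathsf{E}}
\newcommand\pl{\partial}
\newcommand\ot{\otimes}
\newcommand\vep{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Weak Solutions of the Lawson--Osserman Dirichlet Problem}
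\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every multiple of the Hopf map $S^3\to S^2$ is the boundary value of a Lipschitz weak solution of the minimal graph system on the unit ball. Lawson and Osserman showed that large multiples bound no stationary Lipschitz graph. Our result comes from a flexibility theorem with a sharp threshold. Given a linear map with singular values $\tan\theta_i$, the weak solutions with the same boundary values have uniformly bounded area if $\sum\tan^2(\theta_i/2)<1$. For submersions $\R^{m+1}\to\R^m$ with $\sum\tan^2(\theta_i/2)>1$, their area is unbounded, and every nearby smooth map is a uniform limit of weak solutions. The Lawson--Osserman cone lies on the flexible side of this threshold. The proof combines convex integration with exact minimal graphs over surfaces of high genus.
\end{abstract}

\maketitle

\section{Introduction}

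A basic problem in the theory of minimal graphs is to decide which boundary values they can take. In codimension one the area is a convex functional, and the Dirichlet problem on a convex domain has a unique smooth solution. Lawson and Osserman \cite{LO} discovered that existence, uniqueness and regularity all fail in higher codimension. The purpose of this paper is to show that their non-existence example becomes solvable when the system is read in the sense of distributions, and to locate the slopes at which this sets in.

We first recall the two notions of solution. For an $m\times n$ matrix $X$, write $A(X)=\sqrt{\det(I+X^TX)}$.

\begin{defn}
A Lipschitz map $u:\Omega\subset\R^n\to\R^m$ is a \emph{weak solution} of the minimal graph system if $\dv DA(Du)=0$, that is,
\[
\pl_j\bigl(\sqrt{\det g}\,g^{jk}\pl_ku^\alpha\bigr)=0,\qquad g=I+Du^TDu,
\]
in the sense of distributions. It is \emph{stationary} if in addition $\pl_j(\sqrt{\det g}\,g^{jk})=0$.
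\end{defn}

Let $\CH:S^3\to S^2$ be the Hopf map. For large $R$, no stationary Lipschitz map on $B^4$ has boundary values $R\CH$ \cite[Theorem 6.1]{LO}. For $R=\sqrt5/2$ the cone $R|x|\CH(x/|x|)$ is stationary \cite[Theorem 7.1]{LO}. Ding and Yuan \cite{DY} found smooth solutions for $R<\sqrt5/2$, and discontinuous ones for $R>\sqrt5/2$. Our first theorem is the following.

\begin{thm}\label{thm:Hopf}
For every $R>0$ there is a Lipschitz weak solution $u:B^4\to\R^3$ with $u=R\CH$ on $S^3$. If $R\ge\sqrt5/2$, there are such solutions of arbitrarily large area, arbitrarily close to $R|x|\CH(x/|x|)$ in the uniform norm.
\end{thm}

The mechanism is governed by one function of the slope. If $X$ has singular values $\lambda_i=\tan\theta_i$, set
\[
\CT(X)=\sum_i\tan^2\frac{\theta_i}{2}.
\]

\begin{thm}\label{thm:threshold}
Let $X$ be an $m\times n$ matrix and $\Omega\subset\R^n$ a bounded domain.
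\begin{enumerate}
\item If $\CT(X)<1$, every Lipschitz weak solution with boundary values $Xx$ has area at most $C(X)|\Omega|$.
\item Suppose that $\CT(X)>1$, $n=m+1$, and $X$ has rank $m$. There is $\delta>0$ with the following property. If $u_0$ is smooth on $\overline\Omega$ and $|Du_0-X|<\delta$, then for every $\vep>0$ there is a Lipschitz weak solution $u$ with $u=u_0$ on $\pl\Omega$, $|u-u_0|<\vep$, and area greater than $1/\vep$. If the last condition is dropped, the Lipschitz constant can be taken independent of $\vep$.
\end{enumerate}
\end{thm}

All our solutions are real analytic on an open set of full measure. On the Lawson--Osserman cone, $\CT\approx1.04$.

Lawson and Osserman conjectured that every Lipschitz weak solution is stationary \cite[Conjecture 2.1]{LO}, which would extend their non-existence theorem to weak solutions. This is true for $m=1$, and Hirsch, Mooney and Tione \cite{HMT1} proved it for $n=2$. Dimler \cite{Dim} proved it under an invariance hypothesis. Tsai and Wang \cite{TW} proved it by a calibration when $\lambda_j\lambda_k\le1/(r-1)^2$ or $\lambda_j\lambda_k\le\vep/(r-1)$ almost everywhere, where $r$ is the rank and $\vep$ is a small absolute constant; see \cite{CL} for the exact range of their form. Theorem~\ref{thm:threshold} shows that no comparable hypothesis on the boundary data alone can hold uniformly in the rank.

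\begin{cor}\label{cor:affine}
Let $m\ge2$ and $\lambda^2>4m/(m-1)^2$. The linear map $\R^{m+1}\to\R^m$ whose $m$ singular values equal $\lambda$ is the boundary value of infinitely many non-stationary Lipschitz weak solutions. For $m\ge6$ it can be taken distance-decreasing.
\end{cor}

Adding dummy variables and zero components, the conjecture fails for all $n\ge3$ and $m\ge2$. The compactness theorem proved for $n=2$ in \cite{HMT2} also fails in these dimensions.

The general scheme of the proof is convex integration, as developed for elliptic systems by M\"uller--\v{S}ver\'ak \cite{MS} and Sz\'ekelyhidi \cite{Sz}, and one step is a corrugation in the manner of Nash \cite{Nash}. In those works on elliptic systems the iteration is closed by a $T_N$ configuration. Here we close it with a structure that is not a laminate. It is a stack of nearly flat minimal sheets, each with saddles inside and a steep boundary, which carries a large flux across a small drop in height. The use of topology and thin tubes to steer a flux is familiar from three-dimensional homogenization \cite{BMN, CS}. Our positive stresses are built by Calabi's method \cite{Cal}. A different failure of the Dirichlet problem, through vertical parts of minimizers, was found by Mooney and Savin \cite{MoS}.

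The paper is organized as follows. Section~\ref{sec:area} proves the area estimate. Section~\ref{sec:sub} introduces subsolutions and the rules for combining them. In Section~\ref{sec:short} we show that nearly vertical subsolutions can be made exact, assuming one proposition, which is proved in Sections~\ref{sec:stack} and~\ref{sec:periodic}. Section~\ref{sec:main} completes the proofs of the main theorems.

\section{The Area Estimate}\label{sec:area}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(1)]
Take $X$ diagonal, and let $P=\diag\bigl(2/(1+\sec\theta_i)\bigr)$, with $\theta_i=0$ beyond the rank. Let $\mathsf L$ be the symmetric operator on $\R^{n+m}$ with quadratic form $\langle P(y-Xx),y\rangle$. If $T$ is the graph of $X'$, then
\[
\langle P(X'-X),DA(X')\rangle=A(X')\tr(\pi_T\mathsf L).
\]
In the $(x_i,y_i)$-plane, $\mathsf L$ has eigenvalues $1$ and $-\tan^2(\theta_i/2)$, and its first eigenvector makes the angle $\theta_i/2$ with the $y_i$-axis. Thus $\mathsf L=\pi_N-RR^*$, where $N$ is an $m$-plane, $R:N\to N^\perp$ satisfies $|R|^2=\CT(X)$, and $\{0\}\times\R^m=\{v+Rv:v\in N\}$.

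Suppose that an $n$-plane $T$ contains $v+Rv$ with $|v|=1$. Then $|\pi_{T^\perp}v|=|\pi_{T^\perp}Rv|\le|\pi_{T^\perp}R|$, so
\[
\tr(\pi_T\mathsf L)=\tr(\pi_T\pi_N)+|\pi_{T^\perp}R|^2-|R|^2\ge|\pi_Tv|^2+|\pi_{T^\perp}v|^2-\CT(X)=1-\CT(X).
\]
Graphs with $A(X')\to\infty$ accumulate only at such planes. Hence
\[
\langle P(X'-X),DA(X')\rangle\ge\tfrac12(1-\CT(X))A(X')-C
\]
for all $X'$. Now test the system with $P(u-Xx)$.
\end{proof}

\section{Subsolutions}\label{sec:sub}

From now on $m\ge2$ and $n=m+1$.

\begin{defn}
A \emph{state} is a pair $(X,Y)$ of $m\times n$ matrices such that $X$ has rank $m$ and $XY^T$ is symmetric. It is \emph{exact} if $Y=DA(X)$. A \emph{subsolution} is a Lipschitz map $u$ with a bounded divergence-free field $Y$, such that $Du\,Y^T$ is symmetric and $Du,Y$ are locally H\"older continuous on an open set of full measure. It has \emph{defects in $\CA$} if this set is a disjoint union of two open sets, with $Y=DA(Du)$ on the first and $(Du,Y)\in\CA$ on the second.
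\end{defn}

\subsection{Lagrangian coordinates}
Where $u$ is a submersion, complete $y=u(x)$ to positively oriented coordinates $(y,t)$ and write $x=v(y,t)$. Put
\[
G=Dv,\qquad \sigma=(S,W)=(\det G)\,YG^{-T}.
\]
The equations become linear: $S$ is symmetric and $\dv_yS+\pl_tW=0$. They do not involve $v$. We call $\sigma$ the \emph{stress}. The state is exact if $\sigma$ consists of the first $m$ rows of $\sqrt{\det g}\,g^{-1}$, where now $g=G^TG+dy^2$.

A state determines $(G,\sigma)$ up to a linear change of $t$. If $S>0$, the change $t\mapsto t-\ell\cdot y$ can make $W=0$. Columns of $G$ are denoted by subscripts. All sets of states will be invariant under $O(n)\times O(m)$.

Two pairs are \emph{connected with normal $\nu$} if $G_1-G_2=p\ot\nu$ and $(\sigma_1-\sigma_2)\nu=0$. Since $\sigma_1-\sigma_2$ has a kernel, any two pairs with the same $G$ are connected.

Given $(G,\sigma)$ and $\nu$, let $P\subset\R^{n+m}$ be the image of $\nu^\perp$ under $(G,dy)$, with area element $|P|$. For an exact pair, $\sigma\nu$ is the $y$-component of the conormal of $P$ of length $|P|$. The vectors orthogonal to $P$ with $y$-component $\sigma\nu$ form a horizontal line. Therefore:
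\begin{equation}\label{eq:partner}
\parbox{0.85\textwidth}{An exact \emph{partner}, connected to $(G,\sigma)$ with normal $\nu$, exists if and only if this line contains a vector shorter than $|P|$. It depends continuously on the data.}
\end{equation}

We need two tools for the equation $\dv\sigma=0$. Call a force $e$ \emph{balanced} if $\int e\cdot w(u)=0$ for every Killing field $w$ of $\R^m$. The divergence of a compactly supported stress is balanced.

\begin{lem}\label{lem:Bog}
Let $u$ be a smooth submersion on the closure of a bounded connected Lipschitz domain. Every bounded balanced force $e$ is the divergence of a H\"older continuous stress that vanishes on the boundary and is bounded by $C\|e\|_\infty$.
\end{lem}

\begin{proof}
Use Bogovski\u{\i}'s right inverse of the divergence \cite[III.3]{Gal} to solve $dY^\alpha=e^\alpha$ with $(n-1)$-forms in $W^{1,p}_0$, $p>n$. The forms $du^\alpha\wedge Y^\beta-du^\beta\wedge Y^\alpha$ have integral zero, so they equal $dV^{\alpha\beta}$ with $V\in W^{2,p}_0$. Since $u$ is a submersion, one can solve $V^{\alpha\beta}=du^\alpha\wedge B^\beta-du^\beta\wedge B^\alpha$ algebraically. Then $Y+dB$ is the required stress.
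\end{proof}

The symbol $\mathsf A(\xi)\sigma=\sigma\xi$ is onto for $\xi\neq0$. Let $q(\xi)=\det(\mathsf A\mathsf A^*)$, and let $\CP$ be the operator of order $k=2m$ whose symbol is $q(\xi)$ times the projection onto $\ker\mathsf A(\xi)$, as in \cite{Rai}. Its values are divergence-free. Every bounded periodic divergence-free stress of mean zero is $\CP\Phi$ with $\Phi$ periodic and in $W^{k,p}$ for all $p<\infty$.

\subsection{Reductions}
A subsolution on a bounded open set has \emph{boundary value} $Z$ if it remains a subsolution when extended by the constant state $Z$. By Vitali's theorem, the shape of the set does not matter.

\begin{defn}
For an open set $\CA$ of states, $Z\in\CA^\sharp$ if all states near $Z$ are boundary values of uniformly bounded subsolutions with defects in a fixed compact subset of $\CA$. The states in $\emptyset^\sharp$ are called \emph{solvable}.
\end{defn}

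\begin{lem}\label{lem:exhaust}
Let $\CV$ be a bounded open set of states, and $\CA'$ a compact one. Suppose that each $Z\in\CV$ is the boundary value of a subsolution with defects in $\CV\cup\CA'$. Suppose that these are uniformly bounded, and that the defects in $\CV\setminus\CA'$ occupy at most a fixed fraction less than one. Then any subsolution with defects in $\CV\cup\CA'$ can be changed into one with defects in $\CA'$. Its boundary values and normal flux are kept, and $u$ changes arbitrarily little.
\end{lem}

\begin{proof}
In a small Lagrangian ball of radius $r$ with values in $\CV$, cut off $v$ to its affine part and $\sigma$ to its value at the center. The error in $\dv\sigma$ is $O(r^{\alpha-1})$, and Lemma~\ref{lem:Bog} removes it on an annulus at a cost $O(r^\alpha)$. In this way the state becomes locally constant on a fixed fraction of the set where it lies in $\CV\setminus\CA'$. Insert small copies of the given subsolutions there, and repeat. The measure of the remaining set decays geometrically, so the fields stabilize almost everywhere.
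\end{proof}

In particular $(\CA^\sharp)^\sharp=\CA^\sharp$.

\begin{lem}\label{lem:laminate}
Let $Z_1\in\CA^\sharp$ be connected to $Z_0$, which is exact or in $\CA^\sharp$. Then the open segment between them lies in $\CA^\sharp$. In particular, for fixed $G$ the stresses in $\CA^\sharp$ form a convex set.
\end{lem}

\begin{proof}
Let $\CV$ be the union of the open segments with the same normal $\nu$ and nearby endpoints of the same types. It is open by \eqref{eq:partner}. Let $Z\in\CV$, and let $Z+(p\ot\nu,\sigma')$ be the endpoint near $Z_0$.

Given $\vep_0>0$, choose a compactly supported $F\in W^{k,\infty}(\R)$ with $F(s)=s^k/k!$ on $[-1,1]$ and $|F^{(k)}|\le\vep_0$ elsewhere. Let $s$ be the coordinate along $\nu$, let $s'$ be the remaining coordinates, and put $d=\vep(1-|s'|^2)_+$. Add
\[
p\,d\,F^{(k-1)}(s/d)\ \text{ to } v,\qquad \CP\bigl(\sigma'd^kF(s/d)/q(\nu)\bigr)\ \text{ to }\sigma .
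\]
The new $v$ is a homeomorphism, since it is monotone on the lines in the direction $G^{-1}p$. On the lens $|s|<d$ the state is exactly the endpoint. Elsewhere it is $Z+F^{(k)}(p\ot\nu,\sigma')+O(\vep)$. For a suitable fixed $\vep_0$ this lies in $\CV$, unless $Z$ is already close to $Z_1$. The lens takes a fixed fraction of the support, so Lemma~\ref{lem:exhaust} applies.
\end{proof}

The last rule cuts off a periodic subsolution. Suppose that $v$ is linear, with gradient $G$, outside one box in each period cell, called the \emph{core}. Inside the core no Lagrangian coordinates need exist. The \emph{mean stress} $\bar\sigma$ is the constant stress with the same total flux through each face of the cell.

\begin{lem}\label{lem:cutoff}
Suppose that this subsolution has defects in a compact subset of $\CA^\sharp$, and no exact part outside the cores. Let $\tau$ be a Lipschitz function that is constant on each core and equals $t$ near the cell boundaries. Assume that almost everywhere either $\nabla\tau=0$ or $\pl_t\tau\ge c>0$. Suppose that, for some matrix $S_*$, all pairs in a fixed neighborhood of the pairs
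\[
\bigl(G,(S_*,-S_*\nabla_y\tau/\pl_t\tau)\bigr)
\]
lie in $\CA^\sharp$, and stay there when the stress is multiplied by any $\kappa\ge1$. Then $(G,\bar\sigma)\in\CA^\sharp$.
\end{lem}

\begin{proof}
Every nearby pair $Z$ is the mean of a subsolution of the same kind. To see this, add the difference, and cancel it near each core by cutting off its polynomial potentials.

Next, cut off the stress near the cores and apply Lemma~\ref{lem:Bog}. This gives a bounded periodic stress $\bar\sigma+\CP\Phi$ on all of $(y,t)$-space, unchanged near the cell boundaries.

Consider the shell $\{N<|t|+\vep|y|<N+d\}$, where $d$ is ten times the period in $t$. Take the linear map $v$ with the stress $\bar\sigma+\CP(\chi\Phi)$, where $\chi$ falls from $1$ to $0$ in the middle third of the shell. Restore the original subsolution in each cell on which $\chi=1$. The result is bounded independently of $\vep$ and $N$, and its only uncontrolled states lie in the shell.

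Let $\Xi$ be odd in $t$, with $\pl_t\Xi=\kappa$ in the shell and $\pl_t\Xi=0$ elsewhere. Multiply it by a compactly supported function of $t/N$ that equals $1$ on $[-2,2]$. In each restored cell replace $\Xi$ by $\Xi\circ\pi$. Here $\pi$ is a Lipschitz map that is constant on the core, is the identity near the cell boundary, and has last component $\tau$. Now add the divergence-free stress $(\pl_t\Xi\,S_*,-S_*\nabla_y\Xi)$, which vanishes on the restored cores.

Fix $\kappa$ large, and let $\vep\to0$ and $N\to\infty$. At each point the added stress is either $o(1)$, or $\kappa(\pl_t\tau\,S_*,-S_*\nabla_y\tau)+o(1)$ with $\pl_t\tau\ge c$. At the uncontrolled points the second case holds, with $\tau=t$. So the defects inside the outer boundary of the shell lie in a compact subset of $\CA^\sharp$, and those outside are arbitrarily close to $Z$. The inside is a fixed fraction of the support, and Lemma~\ref{lem:exhaust} applies.
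\end{proof}

\section{Short States}\label{sec:short}

Write $\psi=y_m$, and call the space of $(y_1,\dots,y_{m-1},t)$ the \emph{fiber}. A stress is \emph{split} if $e_\psi$ is an eigenvector of $S$, with eigenvalue $S_\psi$, and $W_\psi=0$. A state is \emph{aligned} if its stress is split and $G_\psi$ is orthogonal to the image of the fiber. We write it as $(\gamma,b,\sigma)$, where $\gamma$ is $G^TG$ on the fiber and $b=|G_\psi|$. Let $\sE_b(\gamma)$ be the exact stress for these data. The map $\sE_0$ is a local diffeomorphism from metrics to split stresses.

\begin{defn}
A \emph{limit state} is a pair which, after isometries and a change of $t$, has
\[
G_\psi=0,\qquad W=0,\qquad S=\diag(\Theta_1^{-1},\dots,\Theta_{m-1}^{-1},1),\qquad\Theta_j>1.
\]
Put $\Pi=\prod\Theta_j$. Its stress is $\sE_0(\gamma_0)$, where
\[
\gamma_0=\sum_j(\Theta_j-1)\,dy_j^2+\Pi^{-1}dt^2 .
\]
It is \emph{short} if $G^TG<\gamma_0$ on the fiber. A \emph{neighborhood} of a limit state consists of the states represented by nearby pairs with $\det G>0$.
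\end{defn}

\begin{thm}\label{thm:short}
Every short limit state has a neighborhood of solvable states.
\end{thm}

The proof is a cycle of two reductions. For $\mu\in(0,\infty)^{m-1}$, consider the degenerate metric
\[
\gamma_\mu=(\mu_1dy_1+dt)^2+\sum_{j\ge2}\mu_j^2dy_j^2 .
\]
Given a stress $\sigma_B=(S_B,0)$ with $S_B$ positive and diagonal, and a compact neighborhood $\CN$ of $(\gamma_\mu,\sigma_B)$, put
\[
\CB(a,b_0)=\bigl\{(\gamma,b_0,\sigma)\text{ aligned}:(\gamma,\sigma)\in\CN,\ \sqrt{\det\gamma}=a\bigr\}.
\]

\begin{prop}\label{prop:A}
Fix $\mu$, $\sigma_B$ and $\CN$, and let $b_0$ be small. Every short limit state with $\Theta_j$ close enough to $1+\mu_j^2$ has a neighborhood, independent of $a$, that lies in $\CA^\sharp$ whenever $a$ is small and $\CB(a,b_0)\subset\CA^\sharp$.
\end{prop}

\begin{prop}\label{prop:B}
There are constants $\Theta_*>1$ and $\Pi_*$ with the following property. Let $\mu_1=\max\mu_j$. There are $\sigma_B$, $\CN$, and a compact set $\CK$ of short limit states with
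\[
\Theta_j\ge\Theta_*,\qquad\Pi\le\max\Bigl(\Pi_*,\prod(1+\mu_j^2)\Bigr),
\]
such that, for all small $b_0$ and every neighborhood $\CA$ of $\CK$, we have $\CB(a,b_0)\subset\CA^\sharp$ for all small $a$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:short}, assuming the two propositions]
Choose a compact range $\Theta_j\ge\Theta_{\min}$, $\Pi\le\Pi_0$ that contains the given limit state, with $\Theta_{\min}\le\Theta_*$ and $\Pi_0\ge\Pi_*$. Order the $\Theta_j$ so that the first is the largest. Cover the range by finitely many of the parameter neighborhoods in Proposition~\ref{prop:A}, taking $\sigma_B$ and $\CN$ from Proposition~\ref{prop:B}.

The union of the corresponding sets $\CK$ and the given limit state is compact and lies in the same range. Let $\CA$ be the neighborhood of it given by Proposition~\ref{prop:A}. Fix $a$ small, and let $\CB$ be the union of the sets $\CB(a,b_0)$. Then $\CB$ is compact, $\CB\subset\CA^\sharp$, and $\CA\subset\CO^\sharp$ for every open $\CO\supset\CB$.

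Choose neighborhoods $\CB\subset\CO_2\Subset\CO_1\Subset\CA^\sharp$ on which $S>0$. Then $\overline{\CO_1}\subset\CO_2^\sharp$. Every state of $\CO_2$ has an exact partner with normal $dt$: make $W=0$ and replace $G_t$ by a vector orthogonal to the other columns. The lens in the proof of Lemma~\ref{lem:laminate}, with $\vep_0$ small, makes a fixed fraction exact and leaves defects in $\CO_1$. By Lemma~\ref{lem:exhaust}, $\CO_1$ is solvable, and hence so is $\CA$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
We enlarge the known part of $\CA^\sharp$ by Lemma~\ref{lem:laminate}. No neighborhood below depends on $a$.

\textit{Step 1: states with $b=b_0$.}
Consider an aligned state with $b=b_0$ and $\sqrt{\det\gamma}=a$, near $(\sum\mu_j^2dy_j^2,\sigma_B)$. The shears $G_t\pm G_1/\mu_1$ split it into two states of $\CB(a,b_0)$, up to reflection.

Let $\gamma_1=\sum\mu_j^2dy_j^2+\eta^2dt^2$, with $\eta$ chosen so that $\sE_0(\gamma_1)$ and $\sigma_B$ have the same $S_\psi$. Put $\sigma_1=\sigma_B+\sE_0(\gamma_1)$. An aligned state with $b=b_0$ near $(\gamma_1,\sigma_1)$ has an aligned exact partner with normal $dt$ and $|G_t|\approx2\eta$. Continue the segment from this partner through the state. The area of the fiber decreases to zero, near $(\sum\mu_j^2dy_j^2,2\sigma_B)$. Just before that we meet a state of the previous kind, after rescaling $t$. So all aligned states with $b=b_0$ near $(\gamma_1,\sigma_1)$ lie in $\CA^\sharp$.

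\textit{Step 2: smaller $b$.}
Let $(\gamma,\alpha)$ be near $(\gamma_1,\sqrt3\,\eta\,dt)$, and put $\sigma^*=\sE_0(\gamma+\alpha^2)$. Choose a split $\sigma$ near $\sigma_1$ with the same $S_\psi$ as $\sigma^*$ and with $\sigma\alpha=\sigma^*\alpha$. We claim that
\begin{equation}\label{eq:membrane}
\bigl(\gamma,\ \lambda b_0,\ (1-\lambda)\sigma^*+\lambda\sigma\bigr)\in\CA^\sharp\qquad\text{for }0<\lambda\le1 .
\end{equation}
Let $e_n$ be the unit normal to the image of the fiber. Consider the pairs obtained by changing the $e_n$-component of $G$ to $b\,d\psi+s\alpha$, with stress between $\sigma$ and $\sigma^*$. Any two of them are connected. The two with $(b,s)=(0,\pm1)$ and stress $\sigma^*$ are exact. So \eqref{eq:membrane} follows from two applications of Lemma~\ref{lem:laminate}, once we show that these endpoints, which have $\det G=0$, are limits of genuine partners.

Take $b>0$, $|s|<1$, and $\nu=\alpha+\varkappa\,d\psi$ with $\varkappa=b/(s-q)$. In the graph of the fiber with $s=0$, let $P_0$ be the image of $\ker\alpha$, and let $\ell\perp P_0$ be the image of a vector on which $\alpha=1$. Put $N^2=1+|\ell|^2$. The plane $P$ in \eqref{eq:partner} is spanned by $P_0$ and $e_\psi-\varkappa(\ell+qe_n)$. The vector
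\[
|P_0|\Bigl(\frac{\ell+q^{-1}e_n}{N}+\varkappa Ne_\psi\Bigr)
\]
is orthogonal to $P$ and has the required $y$-component. It is shorter than $|P|$ when $|q|>1$. At $q=\pm1$ it is the conormal of the endpoint, whose tangent plane is not a graph, so the line in \eqref{eq:partner} is tangent to the sphere of radius $|P|$. Hence partners exist for $|q|>1$ and converge to the endpoints as $q\to\pm1$. This proves \eqref{eq:membrane}.

\textit{Step 3: convexity.}
The analytic map $\alpha\mapsto\sE_0(\gamma_1+\alpha^2)$ has image in no affine hyperplane of the split stresses, as one sees at $\alpha=0$. So there are finitely many $\alpha$ near $\sqrt3\,\eta\,dt$ whose images span a simplex with an interior point $\sigma_2$. By \eqref{eq:membrane} and convexity, all aligned states near $(\gamma_1,0,\sigma_2)$ lie in $\CA^\sharp$.

Let $Z$ be the given limit state, with stress $\sigma_Z=\sE_0(\gamma_0)$. After rescaling $t$, $\gamma_0$ is close to $\gamma_1$. For small $\lambda>0$ we can write $\sigma_Z=(1-\lambda)\sE_0(\gamma_2)+\lambda\sigma_2$, with $\gamma_2$ so close to $\gamma_0$ that it still exceeds the metric of $Z$. Every aligned state near $(\gamma_2,0,\sigma_Z)$ is then between an exact state and one just found, with the same $G$. So it lies in $\CA^\sharp$.

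\textit{Step 4: alignment.}
We now drop the word ``aligned''. For a state near $(\gamma_2,0,\sigma_Z)$, rotate $y$ and change $t$ so that $S$ is diagonal and $W=0$. Let $\mathsf m$ be the component of $G_\psi$ tangent to the image of the fiber. It is a smooth function of the state, and it vanishes exactly on aligned states. For $j<m$ and signs $\varsigma,\varsigma'$, put $\nu=dy_j+\varsigma\,d\psi$ and $w=e_j-\varsigma e_\psi$. Consider the line
\[
G+r\,Gw\ot\nu,\qquad S+r(S_\psi-S_j)\,w\ot w,\qquad W+r\varsigma'S_\psi e_j .
\]
Its points are connected and have the same $\det G$. If $G_\psi=0$, the top eigenvector along it is proportional to $e_\psi-\varsigma re_j+O(r^3)$, and
\[
\mathsf m=-\varsigma r^2(G_j+\varsigma'G_t)+O(r^3).
\]
These leading vectors positively span the image of the fiber.

Stresses annihilating $\nu$ move $\mathsf m$ in every direction. So for small $G_\psi$ we can correct the line slightly, by such a stress, to make $d\mathsf m=0$ along it. For suitable $j,\varsigma,\varsigma'$, the two points $r=\pm c\sqrt{|\mathsf m|}$ then have $|\mathsf m|$ smaller by a fixed factor. Iterate. The total displacement is $O(\sqrt{|\mathsf m|})$, and all branches approach a compact set of aligned states of $\CA^\sharp$ with the same $\det G$. Since $\CA^\sharp$ is open, finitely many steps suffice.

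\textit{Step 5: corrugation.}
For a state near $Z$, the difference between $\gamma_2$ and its fiber metric is a sum of squares $\alpha^2$ of covectors on the fiber. Let $p$ be a unit vector in the span of $G(\ker\alpha)$ and $G_\psi$, orthogonal to $G(\ker\alpha)$. Along $G+rp\ot\alpha$, the quantities $\det G$ and $G_\psi$ are fixed. The metric changes by $(r^2+cr)\alpha^2$ for some constant $c$, and this equals $\alpha^2$ for one positive and one negative $r$. Adding the squares in turn splits the state into states covered by Step 4.
\end{proof}

\section{A Stack of Sheets}\label{sec:stack}

This section contains the geometry needed for Proposition~\ref{prop:B}. We work in $\R^3$, with period $T$ in $x_3$. We call the planes $x_1=\mathrm{const}$ \emph{horizontal}, and put
\[
x'=(x_2,x_3),\qquad Q=\{|x_1|\le V/2,\ |x_2|\le4,\ 1\le x_3\le T-1\}.
\]
A closed $1$-form on a surface is regarded as a current flowing along its kernel.

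\subsection{The surface}

\begin{lem}\label{lem:surface}
There is an absolute constant $C_*$ such that for every $\Gamma$ there are $T$ and $j$ with the following property. For all large $V$ there are:
\begin{itemize}
\item a connected smooth surface $M$, equal to $\{x_2=0\}$ outside $Q$;
\item finite unions $E\Subset E^+$ of horizontal convex discs in $M$, where $E$ has area $O(V)$;
\item Lipschitz functions $h_\lambda$ and bounded closed forms $\beta_\lambda$, piecewise smooth and affine in $\lambda\in[0,1]$.
\end{itemize}
They satisfy:
\begin{enumerate}
\item $h_\lambda=x_1$ outside $Q$. For $|x_1|\ge V/2$, $\beta_\lambda$ is a constant multiple of $dx_3$, and $\beta_1=j\,dx_3$.
\item On $E^+$, $h_\lambda$ is harmonic with conjugate differential $\beta_\lambda$. On each disc, the primitive of $dh_0+i\beta_0$ that vanishes at the center has strictly monotone argument along $\pl E^+$.
\item Off $E$, $\beta_\lambda\wedge dh_\lambda$ is bounded below by a positive multiple of the area form, and $|dx'|^2\le C_*(dh_\lambda^2+\beta_\lambda^2)$.
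\item The flux of $\beta_1$ through $\{x_3=0\}$ is at least $2\Gamma jV$.
\end{enumerate}
\end{lem}

Thus the current moves horizontally with bounded speed off $E$, but with mean speed at least $\Gamma$.

\begin{proof}
\textit{The plates.}
Let $D\subset[2,3]\times[3,T-3]$ be a smooth convex domain that reaches both ends of the rectangle, and let $\zeta$ be a Riemann map of $D$ onto the unit disc. Identify the boundary of a thin horizontal plate over $D$, with rounded rim, with the $\zeta$-sphere. The function
\[
f=\frac qN\log\Bigl|\frac{1-\zeta^N/2}{\zeta^N-1/2}\Bigr|
\]
has $N$ positive poles on the top face, near the rim, and negative poles directly below them. On the top face let $E=\{|\zeta^N|\le1/4\}$ and $E^+=\{|\zeta^N|\le3/10\}$, and reflect to the bottom face. These discs are convex by Study's theorem. They have the property in (2), because the logarithm of this M\"obius function of $\zeta^N$ is a convex univalent map of $|\zeta^N|<1/2$.

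Off $E$ we have $|df|\ge q|d\zeta|/15$ on the top face. Fix $q=q(T)$ so that $|dx'|\le|df|$ there. Remove the small discs $|f|>C/N$, where $C=C(T)$ is large.

Stack such plates. On the $i$-th one let $h_0=f+3Ci/N+\mathrm{const}$, with conjugate differential $\beta_0$, so that the values fill an interval of length $V-40T$. Join each top hole to the hole above it by a vertical flat cylinder of height $C/N$ that carries the same current.

There are two exceptions. Fix arcs $I_\pm$ of the unit circle, of small length $l$, at the two ends of $D$. The holes over these arcs are joined instead to the plane $x_2=0$, near $x_3=2$ or $x_3=T-2$. We use thin tubes that are flat cylinders of height $10$. The remaining outer holes of the first and last plates are joined to the plane in the same way, with height $10T$. The tubes follow disjoint arcs whose horizontal length is less than their height.

\textit{The plane.}
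Here $h_0=x_1$, and $\beta_0$ is $dx_3$ plus currents along thin straight strips with $|dx_3|\le|dx_1|$. A strip carries the current leaving a plate over $I_\pm$ to the corresponding entrance of a plate about $30$ higher. The unmatched ends are joined by fans of such strips to uniform currents on the lines $x_1=\pm V/2$.

To attach a tube, slit the plane along the short level segment where its strip ends. On the lip with the larger flux, close up a subarc carrying the excess into a circle, and glue the tube to it. Glue the remainder to the other lip, preserving flux. This creates one cone point of angle $4\pi$. Embed the piece by any piecewise smooth bi-Lipschitz map. Then shrink it by a radial diffeomorphism with bounded derivative, so that (3) holds with an absolute constant.

\textit{The horizontal flux.}
Let $g$ be harmonic on $D$, with normal derivative a standard bump on $I_+$ and minus such a bump on $I_-$, each of mass $\kappa ql$. Then $|dg|\le C'\kappa|df|$ off $E$, with $C'$ absolute, and $|g|\le1$ if $l$ is small. Put $h_\lambda=h_0+\lambda g(x')$ on the plates and cylinders, and cut off $g$ along the tubes.

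The conjugate differential of $g$ on the two faces has sources on the rim. Modify it in each of the $N$ sectors, outside $E^+$, so that this flux enters through the lower tubes over $I_-$ and leaves through the upper tubes over $I_+$. The modified form is at most $C'\kappa$ times $\beta_0$ in size. In the plane, add strips that carry the flux from $I_+$ across $x_3=T$ to a plate about $30$ higher in the next period, with fans for the unmatched ends. Adding $\lambda$ times this form to $\beta_0$ defines $\beta_\lambda$. For a small absolute $\kappa$, (3) is preserved.

Let $I$ be the added flux per unit height of the stack. It is proportional to $N$. The total vertical current is $jT\le T+2\pi q+C''I$, with $C''$ absolute, and the flux through $x_3=0$ is at least $IV/2$ for large $V$. For large $N$ the latter exceeds $jVT/C'''$, with $C'''$ absolute. Now take $T$ large.
\end{proof}

\subsection{The filling}
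We must place $M$ among the level sets of a map that is linear outside $Q$. A \emph{box} for $u:\R^3\to\R^2$ is a piecewise smooth bi-Lipschitz image of $B\times[0,1]$, with $B$ a disc, on which $u$ is the projection to $B$, and which is a chart near $B\times(0,1]$. Call $u$ \emph{tame} if each point $p$ has a neighborhood that is a finite union of boxes over a disc centered at $u(p)$. An example is $(|\zeta|\cos N\arg\zeta,s)$. Tame maps have uniformly full rank almost everywhere.

Let $h_*$ be obtained from $h_0$, or from a small smooth perturbation of it on $E^+$, by replacing it in each disc of $E^+$ with the homogeneous degree-one extension of its boundary values about the center. Here the value at the center is kept. Fix a collar $M\times[-s_0,s_0]$ that is a translation in $x_2$ outside $Q$ and a vertical translation on $E^+$.

\begin{lem}\label{lem:filling}
There is a tame map $(\phi_0,\psi_0)$ that equals $(x_1,x_2)$ outside $Q$, equals $(h_*,s)$ on the collar, and has $|\psi_0|>s_0$ off the collar.
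\end{lem}

\begin{proof}
By Lemma~\ref{lem:surface}(2), $h_*$ is the real part of a flat structure with cone points of angle $2\pi N$ at the centers. Beyond the collar, split each of them by the self-similar family $sP(\zeta/s^{1/N})$, $s\ge0$, cut off away from the point. Here $P$ is a real monic polynomial of degree $N$ with simple real critical points. The critical values are real, so the preimages of the two half-planes give boxes. After an isotopy we have a smooth function with nondegenerate saddles, composed near each with $\zeta\mapsto\zeta/\sqrt{|\zeta|}$.

It remains to extend this function to a smooth map whose only singularities are indefinite folds. The same radial map, in Morse--Bott coordinates along the folds, then makes it tame. For closed fibers such extensions are constructed in \cite{GK}; we give a direct argument.

On each side of $M$, choose $\psi_0$ to be a Morse function, standard near $\pl Q$, with only critical points of index $1$ and $2$, in this order and on distinct levels \cite{Mil}. Its level sets are connected. Near a critical point write $\psi_0=\mathrm{const}\pm(\xi_1^2+\xi_2^2-\xi_3^2)$. The critical level is obtained from a connected surface by identifying two points. On this surface take a function with only nondegenerate saddles, and isotope it to equal $\xi_1$ plus the same constant near both points. Extend it to nearby levels by the same formula near the critical point. The new singularities form an indefinite fold along the $\xi_1$-axis.

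On the regular intervals we must join two functions that have only nondegenerate saddles and are standard near the boundary. Each is harmonic for some metric, by Calabi's argument \cite{Cal}. Indeed, cut-off conjugate forms near the saddles, plus large currents along ascending curves, give a closed form positive on its level curves. Interpolate the metrics and solve the Dirichlet problem on a large convex region, with boundary values $x_1$. The solutions have no interior extrema and, by Hopf's lemma, no boundary critical points. They can therefore be made standard near the boundary. Degenerate critical points are removed one neighborhood at a time, by adding $\operatorname{Re}(\epsilon\zeta)$ in a local conformal coordinate and cutting off away from the critical points. By Sard's theorem a generic small $\epsilon\in\mathbb C$ works for a one-parameter family.
\end{proof}

\begin{lem}\label{lem:lines}
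Let $u$ be the map of Lemma~\ref{lem:filling}.
\begin{enumerate}
\item For each coordinate vector $e$ of $\R^2$ there is a divergence-free stress with $S=f\,e\ot e$, where $f$, $1/f$ and $W$ are bounded. It equals $(e\ot e,0)$ outside a compact subset of $\{|x_1|<V,\ 0<x_3<T\}$, and is independent of $s$ on the collar.
\item Every bounded, piecewise H\"older, compactly supported balanced force is the divergence of a bounded, piecewise H\"older, compactly supported stress.
\end{enumerate}
\end{lem}

\begin{proof}
Every ray parallel to $e$ lifts, from any regular point, to a curve of regular points that leaves $Q$. Indeed, a maximal lift that stays in $Q$ accumulates at some point, and so enters a box at that point, inside which it can be continued. Along such a curve there is a Lagrangian chart, in which any density constant along the lines parallel to $e$ gives a divergence-free stress $f\,e\ot e$.

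Take the constant flux along $e$ through a box. Squeeze it towards the regular end of the $t$-interval on both sides, and continue it along finitely many lifted tubes until it leaves $Q$. Close it up by a negative flux along the same lines, in the standard region near $x_3=T$. A finite sum of such stresses has $f\ge1$ on a neighborhood of $Q$.

Add a large multiple of $(\pl_t\tau\,e\ot e,-\pl_e\tau\,e)$ and normalize. Here $\tau$ is constant on $Q$, equals $t$ outside a compact set, is nondecreasing in $t$, and has $\pl_t\tau\ge1/2$ outside that neighborhood. This gives (1), except for the last claim. For $e_\psi$, choose the lifts and $\tau$ constant along the collar. For $e_\phi$, the flux stays in the level sets of $\psi_0$, so we may use a single one of them throughout the collar.

For (2), integrate each component of the force along its own direction, box by box. Carry the resulting flux out of $Q$ as above, and apply Lemma~\ref{lem:Bog} in the standard region.
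\end{proof}

\section{Periodic Subsolutions}\label{sec:periodic}

In this section we prove Proposition~\ref{prop:B}. Write $\phi=y_1$. For $2\le j\le m-1$, use the arclength coordinates $z_j=(1+\mu_j^2)^{1/2}y_j$ on the graph of the linear map with $|G_j|=\mu_j$. We call these directions \emph{passive}; there are none when $m=2$. A linear change of $y$ preserves the form of the equation $\dv\sigma=0$, and we write all stresses in the coordinates $(\phi,\psi,z,t)$.

Let $G_{a,b}$ have orthogonal columns, with $|G_\phi|=a$, $|G_\psi|=b$, $|G_t|=1$, and the given passive columns. We shall construct periodic subsolutions with linear part $G_{a,b}$.

\subsection{Slices}
A \emph{slice} consists of a function $\phi$, a closed form $\beta$, and two area forms $\kappa,\kappa'$ on $M$. In a local coordinate with $dt=\beta$ it defines the stress
\[
S=\diag(1,\Theta,\varsigma\Theta I),\qquad W=0,\qquad\text{where }\ \kappa=\Theta\,\beta\wedge d\phi,\quad\kappa'=\varsigma\kappa .
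\]
We call $\kappa$ and $\kappa'$ the \emph{tensions}. The slice is \emph{exact} on a horizontal disc if $\phi$ solves the minimal surface equation there, $\beta$ is its conjugate differential on the graph, and both tensions are the area form of the graph. It is \emph{admissible} at a point if
\begin{equation}\label{eq:adm}
4\le\Theta\le\Theta_0,\qquad\tfrac12\le\varsigma\le\varsigma_0,\qquad|dx|^2\le2^{-m}\Theta\,(d\phi^2+\beta^2).
\end{equation}
Here $\varsigma_0<1$ and $\Theta_0$ are fixed below. For fixed $\phi$ and $x$, these conditions are convex in $(\beta,\kappa,\kappa')$. They imply that the corresponding limit state lies in a compact set of short states, with
\begin{equation}\label{eq:Pi}
\Theta_j\ge\min(4,1/\varsigma_0),\qquad\Pi\le2^m\Theta_0\prod_{j\ge2}(1+\mu_j^2).
\end{equation}
Let $\CK$ be this compact set, together with the limit states that appear in Section~\ref{sec:conclusion}. Let $\CA$ be a neighborhood of $\CK$.

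The constants are chosen in the following order. First $C_1$ is large, depending only on $m$. Then come $\Gamma$, the surface of Lemma~\ref{lem:surface} with $V$ large, and a small amplitude $c_1$. All of these are independent of $\mu$. Next $c\ll c_1$, and $\Theta_0=2C_1/c^2$. The period $H$ in $\phi$ is then large. Finally $a$ is small, $\eta$ is small, and $b\to0$.

For $0<A\le c_1$, replace $Ah_\lambda$ near $E^+$ by the solution of the minimal surface equation with the same boundary values on slightly larger discs, and $A\beta_\lambda$ by its conjugate. Cut off the change outside $E^+$. It is $O(A^3)$, and it alters no flux because the discs are simply connected. We keep the notation $(Ah_\lambda,A\beta_\lambda)$, and write $(h,\beta)=(h_1,\beta_1)$.

\textit{The main slice.}
On the \emph{band} $|h|\le V$ take $(ch,c\beta)$. Let it be exact on $E$, and put $\kappa=C_1\beta\wedge dh$ and $\kappa'=\frac23\kappa$ off $E$. Let $\sigma_h$ be its mean stress over the band, and $\sigma_c$ its constant stress where $V/2<|h|<V$. Both have $S_\phi=cj$. The stress $\sigma_c$ has $W=0$, while
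\begin{equation}\label{eq:gain}
W_\phi(\sigma_h)\ge(\Gamma/c)\,S_\phi .
\end{equation}
The ratio of the two tensions in $\sigma_h$ is less than $1$; choose $\varsigma_0$ larger than this ratio. Put
\[
\sigma_\rho=(1-\rho)\sigma_c+\rho\,\sigma_h,\qquad0\le\rho<1 .
\]
Outside the band the main slice has $\phi=ch$ and the constant stress $\sigma_\rho$.

\textit{The jump.}
Let $\beta'=d\tau'$, where $\tau'=x_3$ for $|h|\ge V$, and $\tau'$ is a nondecreasing function of $x_3$, constant on $Q$, for $|h|\le V/2$. In between, interpolate linearly using a cut-off in $h/V$. Add $cN_1\beta'$ to the main slice, and set $W=0$ outside the band.

The ratio of the tensions of $\sigma_h$ to those of $\sigma_c$ is bounded independently of $V$ and $c$. So we can fix $N_1$, independent of both, for which the new slice is admissible outside the band. The horizontal component of $\beta'$ is $O(1/V)$, so for large $V$ the slice is admissible everywhere off $E$. The tensions have not changed.

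\textit{The path.}
We deform this slice through slices that are exact on discs and admissible elsewhere. Outside the band, $\phi$ is an increasing function of $h$ that equals $ch$ for $|\phi|\ge H/4$. There the tensions are uniform, and are chosen so that the totals of $\kappa$ and $\kappa'$ over a period never change. For large $H$ they stay close to their initial values.
\begin{enumerate}
\item[(a)] Increase the amplitude of $\phi$ and of the current from $c$ to $c_1$, keeping the tensions in the band fixed off $E$.
\item[(b)] Raise $\kappa$ off $E$ to a large constant multiple of the area form, with $\kappa'=\frac23\kappa$. Then decrease $\lambda$ from $1$ to $0$.
\item[(c)] Shrink the exact discs. For $0<r\le1$, put on $rE^+$ the rescaled copy of the slice on $E^+$, dilating about each center. On $E^+\setminus rE^+$ use the homogeneous degree-one extensions of the boundary values of $\phi$ and of the primitive of $\beta$. These are nondegenerate by Lemma~\ref{lem:surface}(2). Beforehand, adjust the tensions on $E^+\setminus E$ so that their totals over $E^+$ equal those of the constant multiples in (b), which we keep on $E^+\setminus rE^+$. At $r=0$ we have $\phi=c_1h_*$ on the band.
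\item[(d)] Interpolate linearly, with $\phi$ fixed, to the slice of the filling described next.
\end{enumerate}
In (b) and (c), the slices on the band range over a compact family that is independent of $c$. So they are admissible once the multiple is large and $c$ is small.

For (d), take the map of Lemma~\ref{lem:filling}, with $\phi$ the function of $\phi_0$ reached in (c). Combine the two stresses of Lemma~\ref{lem:lines}(1), giving the $\psi$-flux the mean value $S_\psi$ of the main slice and the $\phi$-flux the value $S_\psi/C_2$. Let the passive stress be the constant multiple of the $\psi$-stress that gives it the right mean. Since $S_\psi\sim1/c$, for a large fixed $C_2$ and small $c$ the conditions \eqref{eq:adm} hold throughout the filling. Monotone reparametrizations of $\phi$ and of $\psi$ keep this diagonal stress divergence-free.

\subsection{A subsolution that is nearly exact on the discs}
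Let $L=18/b$ be the period in $\psi$. Let $\psi_0$ be an increasing function of $\psi$ with slope comparable to $1/L$. It maps $|\psi|\le(1-\eta)L/2$ linearly onto $[-s_0,s_0]$, and equals $b\psi$ for $|\psi|\ge(1-\eta/2)L/2$. So most of the period lies in the collar.

\textit{The map $x$.}
Flatten $Q$ by $(x_1,x_2,x_3)\mapsto(ac\,x_1,x_2,x_3)$. Outside $Q$ this map is $(ac\,h,\psi_0,t)$. Interpolate its second coordinate linearly to $b\psi$, with cut-offs in $t$ and $h/V$. Further out, interpolate the first coordinate to $a\phi$. Each step is monotone in the coordinate it changes, so the result is a bi-Lipschitz homeomorphism, linear outside a core. The interpolation increases horizontal speeds only by an absolute factor, which is absorbed in $C_1$. The vertical speeds are $O(a)$. The passive coordinates are mapped linearly.

\textit{The stress.}
Let $w=(\psi,z)$, and let the passive periods be at least $L$. Use the main slice when $w$ is in a box that fills all but a fraction $C\eta$ of the period cell. Across the boundary of this box make the jump; it changes only tangential fluxes. In a surrounding layer, still in the collar, follow the path (a)--(d), with parameter a smooth function of $w$ whose derivatives of order $i$ are $O(L^{-i})$. Beyond the layer use the filling.

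In the layer we must correct for the dependence on $w$. Let $\kappa^i$ be $\kappa$ for $w_i=\psi$ and $\kappa'$ otherwise, and let $J$ be the vector density dual to $\beta$. Put
\[
Y^{i}=\kappa^i\pl_i+\xi^i,\qquad Y^\phi=J+\sum_i\varrho^i\pl_i+\xi,\qquad\varrho^i=\kappa^i\pl_i\phi+\xi^i\phi .
\]
Here $\xi^i$ and $\xi$ are tangent to $M$ and solve
\[
\dv\xi^i=-\pl_i\kappa^i,\qquad\dv\xi=-\sum_i\pl_i\varrho^i .
\]
The first equation is solvable because the total tensions are constant. Adding a multiple of $J$ to $\xi^i$ makes $\int_M\varrho^i=0$, so the second is solvable too. The field $Y$ is divergence-free and satisfies the symmetry condition.

The corrections are $O(1/L)$. This remains true as $r\to0$ in (c). There the $r$-derivative of a bounded function of $x'/r$ supported in $rE^+$ is the divergence of a bounded field, plus a bounded function.

\textit{The passive ends.}
For $z$ beyond the layer we have a fixed three-dimensional subsolution $(u,Y)$, in coordinates $p=x$ centered in the core. It is tame, has no exact part, and is constant outside a compact set. Let $k$ be the density of its passive stress, equal to $k_0$ outside that set. We shrink it to a point by setting
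\[
x=\lambda(z)p,\qquad y=\lambda(z)u(p),
\]
where $\lambda$ falls slowly and smoothly from $1$ to $0$.

The flux along each $\psi$-line is constant, so $k$ has the same push-forward under $u$ as in the constant state. Hence there is $\xi$ with $\dv\xi=-3k$ and $\xi=-k_0p$ outside a compact set. The compactly supported force $\varrho=ku+Du\,\xi$ has integral zero, since $\dv(u\ot\xi)=\varrho-4ku$. Adding a divergence-free field to $\xi$ in the standard region makes $\varrho$ balanced.

Let $B=\chi\,u\ot\xi$, where $\chi$ is a cut-off equal to $1$ on the support of $\varrho$. Then $\dv B$ is balanced too. Lemma~\ref{lem:lines}(2) gives stresses with $\dv Y_1=\varrho$ and $\dv Y_2=\dv B$. As vector densities in $(p,z)$, take
\[
\lambda^3k\,\pl_j+\lambda^2(\pl_j\lambda)\,\xi
\]
for the passive fluxes, and
\[
\lambda^2Y+\lambda^3\varrho\ot\nabla\lambda+\lambda^2|\nabla\lambda|^2(B-Y_2)-\dv(\lambda^3\nabla\lambda)\,Y_1
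\]
for the other two. A direct computation shows that these are divergence-free, satisfy the symmetry condition, and agree with the constant state outside the shrinking set. The states differ from the product states by $O(|\nabla\lambda|+|\nabla^2\lambda|)$, with constants depending on $L$. We let $\lambda$ vary slowly enough to make this $O(1/L)$. We then take the passive periods so long that these ends occupy a fraction at most $\eta$.

\subsection{Making the discs exact}
Over the discs, $\psi_0$ is linear in $\psi$. So the graph lies in an affine space of dimension $n+1$, and there it is the graph of $\phi$ over a Euclidean domain $\{x'\in r(w)E^+\}$. We put $r=1$ before stage (c).

The minimal surface operator applied to $\phi$ is $O(r^{-1}L^{-2})$, together with its scale-invariant derivatives. The linearized operator has no term of order zero. For small $c_1$ and large $L$, it takes the positive function $Cr-|x'|^2/r$ to a function at most $-1/r$. The maximum principle, Schauder estimates and the contraction principle give an exact solution with the same boundary values. It differs from $\phi$ by $O(L^{-2})$ in the scale-invariant $C^{2,\alpha}$ norm.

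On the annuli $r(E^+\setminus E)$ we have $d\phi\ne0$, so we can parametrize the new graph there by moving $x'$ and keeping $u$. Cut off this displacement in the outer half of the annuli. The map $x$ remains a homeomorphism, because only $x'$ moves.

Let $Y$ be the old stress and $Y_{\rm ex}$ the exact one. Let $v_i$ be the coordinate field $\pl/\pl w_i$ in the coordinates $(x'/r,w)$. On the annuli put
\[
Y_0=\sum_i(\kappa^i-\text{area form})\,Du(v_i)\ot v_i ,
\]
and let $Y_0=0$ on $rE$. This field is tangent to the boundary of $rE$, and $\dv Y_0=O(1/rL)$. Also $Y_{\rm ex}+Y_0-Y=O(1/L)$. For a cut-off $\chi$ equal to $1$ near $rE$, set
\[
\tilde Y=Y+\chi\,(Y_{\rm ex}+Y_0-Y).
\]
This stress is exact on $rE$. Its divergence $e$ is $O(1/rL)$ and is supported in the annuli.

To remove $e$, take a partition of unity $\chi_i(w)$ on balls of radius comparable to $r$. For a Killing field $\mathsf w$, let $\Delta$ be the difference of the vector fields $\mathsf w(u)\cdot\tilde Y$ and $\mathsf w(u)\cdot Y$, each formed with its own $u$. Then
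\[
\int\chi_i\,e\cdot\mathsf w(u)=\sum_kf_{ik}(\mathsf w),\qquad f_{ik}=\int(\chi_i\nabla\chi_k-\chi_k\nabla\chi_i)\cdot\Delta=-f_{ki}.
\]
After rescaling, $f_{ik}=O(1/L)$. For neighboring balls, choose forces $e_{ik}=-e_{ki}$ in the annuli with these moments. Then $\chi_ie-\sum_ke_{ik}$ is balanced. Lemma~\ref{lem:Bog}, applied on the annulus times an enlarged ball, removes it with a stress of size $O(1/L)$. The constants are uniform by scaling. The set where $r=0$ has codimension three, so it is removable for bounded fields.

We have obtained a periodic subsolution that is exact over the discs. In the main box, outside the band, its state is $(G_{a,b},\sigma_\rho)$. All its other defects are within $O(1/L)$ of $\CK$.

\subsection{Conclusion}\label{sec:conclusion}
Say that $\sigma$ is \emph{good} if $(G_{a,b},\sigma)\in\CA^\sharp$ for all small $b$. The good stresses form a convex set, invariant under $W_\phi\mapsto-W_\phi$.

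Include in $\CK$ the limit states $(G_{a,0},\kappa\sigma)$ with $0\le a\le1$, $\kappa\ge1$, and $\sigma$ split and near $\sigma_c$, together with their limits as $\kappa\to\infty$. They satisfy \eqref{eq:Pi}. Then all split stresses in a fixed neighborhood of $\sigma_c$ are good. So are all stresses in a smaller neighborhood, which depends on $\CA$.

Suppose that $\sigma_\rho$ is good. Lemma~\ref{lem:cutoff} applies to our subsolution, with $S_*$ the matrix of $\sigma_c$. Indeed, the margins of the core allow $\nabla_y\tau$ to be $O(T/H)$ in the $\phi$-direction and $O(1/L)$ in the others. The mean stress is
\[
\sigma_\rho+\epsilon(\sigma_h-\sigma_\rho)+O(\eta)+o(1),\qquad\epsilon=2cV/H .
\]
If $\rho'<\rho+\epsilon(1-\rho)$, and first $\eta$ and then $b$ are small, $\sigma_{\rho'}$ is a convex combination of this mean and a stress near $\sigma_c$. So $\sigma_{\rho'}$ is good. Since $\epsilon$ does not depend on $\rho$, every $\sigma_\rho$ with $\rho<1$ is good.

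Let $c=\min(c_*,\Gamma/2\mu_1)$, where $c_*$ is small enough for the construction. Let $S_B$ be the matrix of $\sigma_{1/2}$. In the coordinate $t+\mu_1\phi$, the pair $(\gamma_\mu,\sigma_B)$ has $G=G_{0,0}$ and stress $(S_B,\mu_1S_\phi e_\phi)$. By \eqref{eq:gain} and convexity, a neighborhood of this stress among split stresses is good. The neighborhood is independent of $a$ and $\CA$. All of this is uniform when the passive $\mu_j$ vary slightly, and we enlarge $\CK$ accordingly.

Take $\CN$ small. After a rotation of $y$ and a change of $t$, each state of $\CB(a,b_0)$ is $(G_{a',b_0},\sigma)$, with $a'$ comparable to $a$ and $\sigma$ well inside that neighborhood. Let $\sigma''$ be the diagonal stress with the same $S_\psi$, with $S_\phi=8S_\psi$, passive stress $4S_\psi I$, and $W=0$. For a small fixed $\vartheta$, the stress $\sigma'=(\sigma-\vartheta\sigma'')/(1-\vartheta)$ is good. If $b_0\le\vartheta$, the state lies between
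\[
(G_{a',b},\sigma')\qquad\text{and}\qquad(G_{a',b''},\sigma''),
\]
which are connected with normal $d\psi$. Here $b$ is as small as we like and $0<b''\le1$.

The first state lies in $\CA^\sharp$. The second is within $O(a)$ of a short limit state, with the roles of $\phi$ and $\psi$ exchanged. These limit states form a compact set satisfying \eqref{eq:Pi}, and we include them in $\CK$. Hence $\CB(a,b_0)\subset\CA^\sharp$ for small $a$.

Finally, \eqref{eq:Pi} gives
\[
\Pi\le C(m)\,\max\bigl(c_*^{-2},\,\mu_1^2/\Gamma^2\bigr)\prod_{j\ge2}(1+\mu_j^2).
\]
Choose $\Gamma^2\ge C(m)$. If $c<c_*$, the right side is at most $\prod(1+\mu_j^2)$. If $c=c_*$, all $\mu_j$ are at most $\Gamma/c_*$, and the right side is at most a constant $\Pi_*$. This completes the proof of Proposition~\ref{prop:B}. \qed

\section{Proofs of the Main Theorems}\label{sec:main}

It remains to pass from nearly vertical states to states of given slope. This is possible when the stress is very large, that is, when $G_t$ is very small.

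\begin{prop}\label{prop:collapsed}
Let $\lambda_k>0$ and $0<S_k<1$ for $k=1,\dots,m$. Suppose that the numbers
\[
w_k^*=S_k-\frac{S_k^2}{\lambda_k^2(1-S_k)}
\]
are positive and that $\sum w_k^*>1$. Then all states near
\[
G_k=\lambda_k^{-1}e_k,\qquad G_t=0,\qquad S=\diag(S_k),\qquad W=0
\]
are solvable.
\end{prop}

\begin{proof}
Choose $0<\bar w_k<w_k^*$ with $\sum\bar w_k=1$. Define $s_k\in(0,1)$ and $\mu_k>0$ by
\[
S_k=\bar w_k+(1-\bar w_k)s_k,\qquad S_k/\lambda_k=(1-\bar w_k)s_k\mu_k .
\]
The inequality $\bar w_k<w_k^*$ says that $\mu_k^2<1/s_k-1$. For $w$ in the standard simplex, let $Z(w)$ be the diagonal pair with $G_t=0$, $W=0$ and
\[
S_k(w)=w_k+(1-w_k)s_k,\qquad S_k(w)|G_k|=(1-w_k)s_k\mu_k .
\]
Then $Z(\bar w)$ is the given pair. At the vertices, $Z(w)$ is a short limit state. We show by induction on the number of nonzero $w_k$ that all states near $Z(w)$ are solvable.

Suppose that $w_i,w_j>0$. Write $w$ as a convex combination of the two points $w^\pm$ at which the line in the direction $e_i-e_j$ leaves the simplex. Both $S_k$ and $S_k|G_k|$ are affine in $w$, and $G_k$ depends only on $w_k$. Rescale the stresses of $Z(w^\pm)$ so that both have $S_j=S_j(w)$, and adjust the weights accordingly. The weighted means of $S$, of $G_j$, and of $S_iG_i$ are then those of $Z(w)$.

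Take a state very close to $Z(w)$. First split it by the shears $G_t\pm\vep G_i$, where $\vep$ is small but much larger than $|G_t|$. Then split each part with normal $dy_j$. In doing so, multiply $G_j$ by a positive factor and change the entries $S_k$, $k\ne j$, so that they are close to those of $Z(w^\pm)$. Also give the two parts components $W_i^\pm$ of size $O(1/\vep)$ and mean zero.

Changing $t$ to remove $W_i^\pm$ replaces $G_i$ by $G_i+G_tW_i^\pm/S_i^\pm$. The condition on the mean of $S_iG_i$ allows us to choose $W_i^\pm$ so that this is close to the column of $Z(w^\pm)$. The two parts are then near $Z(w^\pm)$, and are solvable by induction. Lemma~\ref{lem:laminate} finishes the step.
\end{proof}

By Lemma~\ref{lem:exhaust}, a subsolution with values in a compact set of solvable states can be changed into a Lipschitz weak solution. The solution is uniformly close to it and has the same boundary values. It is $C^{1,\alpha}$, hence analytic, on an open set of full measure. The integral $\int\langle Du,Y\rangle$ is unchanged. Since $\langle X,DA(X)\rangle\le mA(X)$, the solution has area at least $\frac1m\int\langle Du,Y\rangle$.

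\begin{proof}[Proof of Theorem~\ref{thm:threshold}(2)]
For $S_k=1-\cos\theta_k$ we have $w_k^*=\tan^2(\theta_k/2)$, so Proposition~\ref{prop:collapsed} applies. Take $X$ diagonal, and use the constant stress $(\diag(S_k),0)$ in the coordinates $(u_0,Kx_n)$. If $\delta$ is small and $K$ is large, this is a subsolution with values in a compact set of solvable states. Its integral $\int\langle Du_0,Y\rangle$ is proportional to $K$. For fixed $K$, the Lipschitz bound does not depend on $\vep$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
The hypothesis on $\lambda$ is equivalent to $\CT(X)>1$. A stationary map with boundary values $Xx$ equals $Xx$. Indeed, each component of $u-Xx$ is then weakly harmonic on the graph, and vanishes on the boundary. So the solutions of large area are not stationary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Hopf}]
For $R<\sqrt5/2$ use the smooth solutions of \cite{DY}. For $R\ge\sqrt5/2$, let $u_0=R|x|\CH(x/|x|)$. Its singular values are $(R,2R,2R)$, the first in the radial direction. Let $\pi_r$ be the projection onto that direction, and put
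\[
Y=K\,Du_0\bigl(8\pi_r+3(I-\pi_r)\bigr).
\]
Since $\Delta_{S^3}\CH=-8\CH$, the bounded field $Y$ is divergence-free on $B^4$. The states of $(u_0,Y)$ form a single orbit of the isometry group. They have $W=0$ and $S$ proportional to $\diag(8,12,12)$.

Normalize $S=\diag(\frac25,\frac35,\frac35)$, so that $|G_t|$ is proportional to $1/K$. At $R=\sqrt5/2$,
\[
w_1^*=\frac25-\frac{16}{75}=\frac{14}{75},\qquad w_2^*=w_3^*=\frac35-\frac9{50}=\frac{21}{50},\qquad\sum w_k^*=\frac{77}{75}>1 ,
\]
and each $w_k^*$ increases with $R$. By Proposition~\ref{prop:collapsed}, these states are solvable for all large $K$. The resulting weak solutions have boundary values $R\CH$, are as close to $u_0$ as we like, and have area at least a constant multiple of $K$.
\end{proof}

\begin{rmk}
The threshold in Theorem~\ref{thm:threshold} is sharp for area bounds. We do not determine the exact range of $X$ for which the linear map is the only weak solution. Our solutions have very large gradient on small sets, so they do not decide whether a weak solution that is area-decreasing almost everywhere must be stationary when the rank exceeds two.
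\end{rmk}

\end{document}
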